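\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\title{Tangent spaces of definite unitary eigenvarieties at critical and endoscopic points}
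\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F80, 11F55)}

\begin{document}

\begin{abstract}
We extend Bergdall's bound for the tangent spaces of definite unitary eigenvarieties to classical points with reducible Galois representation. The new term counts the cycles in a graph whose vertices are the irreducible constituents. If the critical types are products of distinct simple transpositions and the adjoint Selmer group vanishes, then the bound is attained and the completed local ring is an explicit ring of invariants, which is regular exactly when the graph is a forest. For irreducible Galois representations we prove a necessary and sufficient condition for smoothness with no hypothesis on Selmer groups, on $p$, or on the residual representation.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$. The tangent space of an eigenvariety at a classical point depends on how critical the point is. For definite unitary groups, Bergdall \cite{Ber} bounded its dimension by the sum of the dimension of an adjoint Selmer group and an explicit function of the critical types. He deduced smoothness when the Selmer group vanishes and the function takes its least value. His theorem requires the Galois representation to be irreducible, and examples of Bella\"iche \cite{Bel} show that the conclusion can fail otherwise.

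This article has two aims. The first is to find the correct bound at reducible points, and to compute the local ring there when the critical types are minimal. The second is to decide smoothness at irreducible points without using Selmer groups or the Taylor--Wiles method. We now fix notation and state the results.

\subsection{Critical types and critical graphs}
The setting is that of \cite[Section 4]{Ber}. Let $F/F^+$ be a CM extension, unramified at all finite places, in which the places above $p$ split. Put $d=(F^+:\Q)$. Let $\mathbf G$ be a unitary group in $n$ variables for $F/F^+$, compact at infinity and quasi-split at the finite places. Let $U^p=\prod U_{\mathfrak l}$ be a tame level which is hyperspecial outside a finite set $\Sigma$ of split places containing those above $p$. We write $X$ for the eigenvariety of tame level $U^p$, over a large finite extension $L$ of $\Q_p$. It is reduced and equidimensional of dimension $dn$.

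Choose a place $\tilde v$ of $F$ above each $v\mid p$. The letter $\tau$ runs over the $d$ embeddings $F_{\tilde v}\hookrightarrow L$, as $v$ varies. Throughout, $x$ is a classical point of $X$. It consists of an automorphic representation $\pi$, unramified above $p$, with Galois representation $\rho:G_F\to\GL_n(L)$, and of an ordering $\phi_{v,1},\dots,\phi_{v,n}$ of the crystalline eigenvalues of $\rho$ at each $\tilde v$. Let $q_v$ be the order of the residue field at $v$. We call $x$ \emph{generic} if
\[
\phi_{v,i}/\phi_{v,j}\notin\{1,q_v\}\qquad\text{for all $v\mid p$ and $i\neq j$.}
\]
If $\rho$ is irreducible then the ratio $q_v$ never occurs, by purity.

Suppose $x$ is generic, and let $h_{1,\tau}<\dots<h_{n,\tau}$ be the $\tau$-Hodge--Tate weights. The \emph{critical type} $\sigma_\tau\in S_n$ is defined as follows: for each $j$, the $\tau$-Hodge filtration on the sum of the first $j$ crystalline eigenspaces jumps at $h_{\sigma_\tau(1),\tau},\dots,h_{\sigma_\tau(j),\tau}$. An \emph{inversion} of $\sigma\in S_n$ is a pair $i<j$ with $\sigma(i)>\sigma(j)$. We write $\ell(\sigma)$ for the number of inversions and $c(\sigma)$ for the number of orbits of $\sigma$. We call $\sigma$ \emph{boolean} if it is a product of distinct simple transpositions. A product of $k$ of these has $k$ inversions and $n-k$ orbits, so $\ell(\sigma)+c(\sigma)=n$ for boolean $\sigma$.

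Write $\rho=\rho_1\oplus\dots\oplus\rho_r$ with the $\rho_a$ absolutely irreducible. They are pairwise non-isomorphic, because the Hodge--Tate weights are distinct. We have $\rho^\perp\simeq\rho(n-1)$, where $\perp$ denotes the conjugate dual. We call $x$ \emph{elliptic} if $\rho_a^\perp\simeq\rho_a(n-1)$ for every $a$. This is automatic when $r=1$. Every generic point should be elliptic, since this follows from the conjectured irreducibility of the Galois representations attached to cusp forms on general linear groups.

\begin{definition}
The \emph{critical graph} $\cC_x$ has vertices $1,\dots,r$. For each $\tau$ above $v$ and each inversion $(i,j)$ of $\sigma_\tau$ such that $\phi_{v,i}$ and $\phi_{v,j}$ belong to different constituents $\rho_a$ and $\rho_b$, it has one edge joining $a$ and $b$. The graph $\cC_x^+$ is obtained by adding $\dim H^1_f(G_F,\rho_a\otimes\rho_b^\vee)$ further edges between $a$ and $b$, for all $a<b$.
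\end{definition}

A \emph{cycle} in a graph $\cC$ is a set of $k\geq2$ edges forming a closed path through $k$ distinct vertices. In particular two parallel edges form a cycle. We write $\cyc(\cC)$ for the number of cycles, and call $\cC$ a forest if there are none.

\subsection{Main results}
The action of $G_F$ on $\ad\rho$ extends to $G_{F^+}$ (see Section \ref{ss:galois}).

\begin{theorem}\label{thm:A}
If $x$ is generic and elliptic, then
\[
\dim T_{X,x}\leq\dim H^1_f(G_{F^+},\ad\rho)+\sum_\tau\bigl(\ell(\sigma_\tau)+c(\sigma_\tau)\bigr)+\cyc(\cC_x^+).
\]
\end{theorem}

The last term vanishes when $\rho$ is irreducible. The minimal eigenvariety of \cite{Ber} is closed in $X$, so we recover \cite[Theorem 1.2]{Ber}. Our second result shows that the new term is sharp. Let $S=\{\pm1\}^r$, with coordinate characters $\epsilon_1,\dots,\epsilon_r$.

\begin{theorem}\label{thm:B}
Suppose that $x$ is generic and elliptic and that every $\sigma_\tau$ is boolean. Assume either that $H^1_f(G_{F^+},\ad\rho)=0$ or that $\rho$ is irreducible. Then
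\[
\widehat\cO_{X,x}\simeq L[[z_1,\dots,z_{dn}]]^S.
\]
Here each edge of $\cC_x$, with ends $a$ and $b$, accounts for one variable, on which $S$ acts by $\epsilon_a\epsilon_b$, and $S$ fixes the other variables. In particular $X$ is normal and Cohen--Macaulay at $x$,
\[
\dim T_{X,x}=dn+\cyc(\cC_x),
\]
and $X$ is smooth at $x$ if and only if $\cC_x$ is a forest.
\end{theorem}

The smoothness result \cite[Corollary 1.3]{Ber} assumes both irreducibility and the vanishing of the Selmer group. Theorem \ref{thm:B} needs only one of the two. Example \ref{ex:cm} gives reducible cases in which the vanishing is known. At irreducible points we also prove the converse, and we allow repeated crystalline eigenvalues.

\begin{theorem}\label{thm:C}
Suppose that $\rho$ is irreducible and that its linearized crystalline Frobenius is semi-simple at each $\tilde v$. Then $X$ is smooth at $x$ if and only if $\phi_{v,1},\dots,\phi_{v,n}$ are distinct for every $v$ and every $\sigma_\tau$ is boolean.
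\end{theorem}

Semi-simplicity is automatic when the eigenvalues are distinct, and it is conjectured in general.

We compare these statements with earlier work. For irreducible $\rho$, the Selmer group vanishes if $\rho$ remains irreducible over $F(\zeta_{p^\infty})$. This is a theorem of Thorne \cite{Th}, extending Newton--Thorne \cite{NT}, and in that case smoothness at the boolean points considered in \cite{Ber} follows. In the other direction, Breuil, Hellmann and Schraen proved that generic points with a non-boolean critical type are singular, provided that $p>2$, that $U^p$ is small enough and that $\bar\rho(G_{F(\zeta_p)})$ is adequate \cite[Theorem 1.2]{BHS2}. The boolean condition itself first appeared in \cite{BHS1}. Theorem \ref{thm:C} has none of these hypotheses.

For reducible $\rho$, Bella\"iche \cite{Bel} found points at which the components of the eigenvariety are not factorial, without determining the local ring. The work closest to Theorem \ref{thm:B} is that of Johansson and Ludwig \cite{JL}. They predicted that an eigenvariety near an endoscopic point is a quotient by the centralizer of the Galois representation. They proved this for $\mathrm{SL}_2$, where the cover is supplied by the eigenvariety of $\GL_2$. The singularities in their Theorem D are those which we find when $r=2$.

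Our results fall short of a full criterion at reducible points. There, Theorem \ref{thm:B} keeps the Selmer hypothesis, and for non-boolean critical types we prove only the upper bound.

\subsection{Sketch of proof}
For Theorem \ref{thm:A} we construct a finite cover of a neighborhood of $x$, with an action of $S$, which carries a genuine conjugate self-dual representation. This is a self-dual variant of the adapted representations of Bella\"iche and Chenevier \cite[Chapter 1]{BC1}. We bound the tangent space of the cover as a representation of $S$, using the local model of \cite{BHS2}, and then take invariants.

At irreducible points we use theta operators in place of Selmer groups. For each simple root $\beta$, let $\alpha_\beta$ be the corresponding coordinate on weight space. There is a function $Y_\beta$, defined by the Galois representation, which kills the companion forms attached to $\beta$. At a boolean point $\alpha_\beta=u_\beta Y_\beta$, and it follows that only classical forms survive modulo the $u_\beta$ and the central weights. Multiplicity one then shows that these functions are coordinates on $X$. This last step is modeled on Chenevier's argument at non-critical points \cite[Section 4]{Ch2}.

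Conversely, at a smooth point we recover the factorization $\alpha_\beta=u_\beta Y_\beta$ from the principle that partially classical forms are partially de Rham (compare \cite{Di,Wu}). The next term of the BGG resolution then forces the critical types to be boolean. The comparison of Verma modules with the local model goes back to \cite{BHS2,HHS}, where it is carried out on patched eigenvarieties.

\subsection{Organization}
Section \ref{s:reminder} recalls the $p$-adic Hodge theory that we use, and Section \ref{s:flags} contains the linear algebra. Theorem \ref{thm:A} and the first case of Theorem \ref{thm:B} are proved in Section \ref{s:endoscopic}. The second case and Theorem \ref{thm:C} are proved in Section \ref{s:irreducible}.

\subsection{Notations and conventions}
We enlarge $L$ when convenient. The cyclotomic character $\chi$ has Hodge--Tate weight $-1$, and $\HT_\tau(\delta)$ is the $\tau$-Hodge--Tate--Sen weight of a character $\delta$. The unramified character sending a uniformizer to $\phi$ is $\unr(\phi)$. We put $[j]=\{1,\dots,j\}$ and $s_j=(j\;\,j+1)$. The elementary matrices are $E_{ij}$. For a matrix $g$ we write $g_{[a,b]}$ for its upper left $a\times b$ block, and we put $Y_j=\det g_{[j,j]}$ and $Y_0=1$.

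\section{Reminder on $(\varphi,\Gamma)$-modules}\label{s:reminder}

Let $K/\Q_p$ be finite. Let $\varrho:G_K\to\GL_n(L)$ be crystalline with distinct Hodge--Tate weights $h_{i,\tau}$. Fix a generic ordering $\phi_1,\dots,\phi_n$ of its crystalline eigenvalues, with critical types $\sigma_\tau$. Below, $B$ is a local Artin $L$-algebra with residue field $L$. By passing to the limit we use the same notions over complete local noetherian $L$-algebras.

\subsection{Triangulations after inverting $t$}
Let $\cR_B$ be the Robba ring of $K$ with coefficients in $B$. The ordering defines a filtration of $D_{\rm rig}^\dagger(\varrho)[1/t]$ with graded pieces $\cR_L(\unr(\phi_i))[1/t]$. A deformation $\varrho_B$ is \emph{quasi-trianguline} if this filtration lifts to $D_{\rm rig}^\dagger(\varrho_B)[1/t]$, with graded pieces $\cR_B(\delta_{i,B})[1/t]$ for characters $\delta_{i,B}$ lifting $\unr(\phi_i)$.

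\begin{proposition}[Breuil--Hellmann--Schraen]\label{prop:bhs}\leavevmode
\begin{enumerate}
\item[(a)] Being quasi-trianguline is a closed condition on deformations. The lifted filtration and the characters $\delta_{i,B}$ are unique.
\item[(b)] Let $Z$ be a reduced affinoid carrying a representation $\varrho_Z$ of $G_K$ and characters $\delta_1,\dots,\delta_n:K^\times\to\cO(Z)^\times$. Suppose that $\varrho_z$ is trianguline with parameter $(\delta_{i,z})$ for a Zariski dense set of points $z$. Let $y\in Z(L)$ satisfy $\varrho_y=\varrho$ and
\begin{equation}\label{eq:deltaw}
\delta_{i,y}=\unr(\phi_i)\prod_\tau\tau^{-h_{w_\tau(i),\tau}}
\end{equation}
for permutations $w_\tau$. Then the deformation of $\varrho$ to $\widehat\cO_{Z,y}$ is quasi-trianguline, with characters $\delta_i\prod_\tau\tau^{h_{w_\tau(i),\tau}}$.
\end{enumerate}
\end{proposition}

Part (a) is in \cite[Sections 3.3--3.4]{BHS2}. In (b), a neighborhood of $y$ maps to the trianguline variety, and \cite[Proposition 3.7.2]{BHS2} applies.

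\subsection{Almost de Rham deformations}\label{ss:pdr}
We recall the following from \cite{Fo} and \cite[Sections 3.1--3.3]{BHS2}. Let $D^+_{\rm dif}(\varrho_B)$ be Fontaine's differential module, and let $\nabla$ be the infinitesimal action of $\Gamma_K$, normalized by $\nabla t=t$. Let $\mathbf D_\tau$ be the $\tau$-component of the subspace of $D^+_{\rm dif}(\varrho_B)[1/t]$ on which $\Gamma_K$ acts unipotently. It is free of rank $n$ over $B$, and its formation commutes with base change. The deformation is de Rham if and only if $\nabla=0$ on every $\mathbf D_\tau$. The submodules ${\rm Fil}^k=\mathbf D_\tau\cap t^kD^+_{\rm dif}(\varrho_B)$ form a $\nabla$-stable full flag, with jumps at the $h_{j,\tau}$.

If $\varrho_B$ is quasi-trianguline, its filtration gives a second $\nabla$-stable full flag. Choose a basis $(e_i)$ such that $e_1,\dots,e_j$ span the $j$th step of that flag. Choose a basis $(e_i')$ such that $e'_j,\dots,e'_n$ span ${\rm Fil}^{h_{j,\tau}}$. We can arrange that $e_i\equiv e'_{\sigma_\tau(i)}$ modulo $\m_B$. Let $\nu=\nu_\tau$ and $\nu'=\nu'_\tau$ be the matrices of $\nabla$ in these bases, and let $g=g_\tau$ be the change of basis. Then
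\begin{equation}\label{eq:triple}
g\nu=\nu'g,\qquad\text{$g$ is invertible, $\nu$ is upper triangular, $\nu'$ is lower triangular.}
\end{equation}
The matrix $\nu$ vanishes modulo $\m_B$, and the reduction $\bar g$ is the permutation matrix with entries $1$ at $(\sigma_\tau(i),i)$. We have $\nu_{ii}=-\HT_\tau(\delta_{i,B})$, and the $\tau$-Hodge--Tate--Sen weights of $\varrho_B$ are the $h_{j,\tau}-\nu'_{jj}$.

In Proposition \ref{prop:bhs}(b), the weights of $\varrho_Z$ are the $\HT_\tau(\delta_i)$, by density. So over $\widehat\cO_{Z,y}$ we have
\begin{equation}\label{eq:diag}
\nu'_{w_\tau(i),w_\tau(i)}=\nu_{ii}=h_{w_\tau(i),\tau}-\HT_\tau(\delta_i).
\end{equation}

\section{Pairs of flags}\label{s:flags}

This section is a study of the equation \eqref{eq:triple}. All rings are $L$-algebras.

\subsection{Relative positions}

\begin{lemma}\label{lem:rank}
Let $(g,\nu,\nu')$ satisfy \eqref{eq:triple} over a field. Suppose that the $\nu_{ii}$ are distinct and that $\nu'_{w(i),w(i)}=\nu_{ii}$ for a permutation $w$. Then $g_{[a,b]}$ has rank $\#\{i\leq b: w(i)\leq a\}$.
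\end{lemma}

\begin{proof}
The block $g_{[a,b]}$ is the natural map from the sum of the eigenlines for the $\nu_{ii}$ with $i\leq b$ to the quotient of the whole space with eigenvalues $\nu'_{11},\dots,\nu'_{aa}$.
\end{proof}

\begin{lemma}\label{lem:boolean}
A permutation $\sigma$ is boolean if and only if, for each $1\leq j\leq n-2$,
\begin{equation}\label{eq:boolean}
\sigma[j]\subset[j+1]\quad\text{or}\quad\sigma^{-1}[j]\subset[j+1].
\end{equation}
\end{lemma}

\begin{proof}
By the tableau criterion for the Bruhat order, the first inclusion fails exactly when $\sigma\geq s_{j+1}s_j$, and the second fails exactly when $\sigma\geq s_js_{j+1}$. Fix a reduced word for $\sigma$. By the subword property, \eqref{eq:boolean} fails exactly when the word contains $s_j$ and $s_{j+1}$ in both orders. This forces a repeated letter. Conversely, two consecutive occurrences of $s_i$ in a reduced word are separated by $s_{i-1}$ or $s_{i+1}$.
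\end{proof}

\subsection{Boolean critical types}
For $g\in\GL_n(B)$, let $\s(g)$ be the module of upper triangular matrices $\nu$ such that $g\nu g^{-1}$ is lower triangular with the same diagonal as $\nu$. For $\nu\in\s(g)$ and $j<n$ put $\alpha_j=\nu_{jj}-\nu_{j+1,j+1}$. Part (a) below underlies the tangent space computation of \cite[Section 2.5]{BHS2}.

\begin{proposition}\label{prop:factor}
Let $B$ be local with residue field $L$, and suppose that $\bar g$ is the permutation matrix of $\sigma$.
\begin{enumerate}
\item[(a)] The space $\s(\bar g)$ is spanned by the $E_{ij}$ for the inversions $(i,j)$ of $\sigma$, and by the diagonal matrices that are constant on the orbits of $\sigma$. Its dimension is $\ell(\sigma)+c(\sigma)$.
\item[(b)] If $\sigma$ is boolean and $\nu\in\s(g)$ vanishes modulo $\m_B$, then $\alpha_j\in\m_BY_j$ for all $j<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
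The $(\sigma(i),\sigma(j))$ entry of $\bar g\nu\bar g^{-1}$ is $\nu_{ij}$, which gives (a).

For $1\leq j\leq n$, let $P_j$ be the matrix whose first $j$ rows are $\adj(g_{[j,j]})\,g_{[j,n]}$ and whose other rows vanish. Here $\adj$ is the adjugate. The first $j$ columns of $gP_jg^{-1}$ are $g_{[n,j]}\adj(g_{[j,j]})$, and its other columns vanish. Both matrices have upper left block $Y_j\cdot1_j$. Hence $P_j\in\s(g)$.

We claim that the reductions $\bar P_j$ are linearly independent. If $\sigma[j]=[j]$, then $\bar P_j=\pm(E_{11}+\dots+E_{jj})$. Otherwise, by Lemma \ref{lem:boolean} (or trivially, if $j=n-1$), there is exactly one $a\leq j$ with $\sigma(a)>j$ and exactly one $b>j$ with $\sigma(b)\leq j$. Then $\adj(\bar g_{[j,j]})=\pm E_{a,\sigma(b)}$ and $\bar P_j=\pm E_{ab}$. If the same pair $(a,b)$ occurred for $j$ and for some $j'>j$, then $\sigma(a)>j+1$ and $b>j+1$, contradicting \eqref{eq:boolean}. This proves the claim.

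Since $\dim\s(\bar g)=n$, the $\bar P_j$ form a basis of $\s(\bar g)$. Now $\s(g)$ is the kernel of a map of finite free modules, and the $P_j$ span a direct summand of its source. On a complement the map is injective modulo $\m_B$, hence injective. So the $P_j$ form a basis of $\s(g)$. Write $\nu=\sum u_jP_j$. Then $u_j\in\m_B$, and comparing diagonals gives $\alpha_j=u_jY_j$.
\end{proof}

\subsection{Pairs of flags over a regular ring}
The next two results are used only for Theorem \ref{thm:C}.

\begin{proposition}\label{prop:regular}
Let $A$ be a regular local ring, $g\in\GL_n(A)$ and $\nu\in\s(g)$. Suppose that $\alpha_1,\dots,\alpha_{n-1}$ is part of a system of parameters. Put $u_j=\gcd(\alpha_j,\nu_{j,j+1})$ and $y_j=\alpha_j/u_j$.
\begin{enumerate}
\item[(a)] We have $Y_j=y_jf_j$ with $f_j\in A$ coprime to $\alpha_j$.
\item[(b)] Suppose that $u_1,\dots,u_{n-1}$ is part of a regular system of parameters. Suppose also that $\nu$ is diagonalizable over the fraction field of $A_j=A/(u_{j+1},\dots,u_{n-1})$ for $0\leq j\leq n-1$. Then every $f_j$ is a unit.
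\end{enumerate}
\end{proposition}

\begin{proof}
Put $\nu'=g\nu g^{-1}$. We use repeatedly that a prime containing $k$ independent linear combinations of the $\alpha_i$ has height at least $k$.

(a) Let $\p$ be a prime of height one containing $\alpha_j$. The differences $\nu_{aa}-\nu_{bb}$ with $a<b$ and $(a,b)\neq(j,j+1)$ are units in $A_\p$. So over $A_\p$ we can conjugate $\nu$ by an upper unitriangular matrix, and $\nu'$ by a lower one, to make both block diagonal. There is one $2\times2$ block, in position $\{j,j+1\}$, the other blocks have size one, and the diagonal blocks are unchanged. This operation preserves $Y_j$, and it forces $g$ to be block diagonal too.

Let $(b,b')$ be the first row of the $2\times2$ block of $g$. It is unimodular, and $Y_j$ is a unit times $b$. The $(j,j+1)$ entry of \eqref{eq:triple} reads $b\,\nu_{j,j+1}=b'\alpha_j$. Hence $(\alpha_j,\nu_{j,j+1})$ is a unit times $u_j\cdot(b,b')$. Thus $Y_j$ and $y_j$ have the same valuation at $\p$, which proves (a).

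(b) Subtracting a scalar matrix, we assume that $\nu_{nn}=0$. We argue by induction on $j$, and work in the domain $A_j$. There $\nu_{kk}=0$ for $k>j$, and $\nu_{jj}=\alpha_j\neq0$. Since $\nu$ is diagonalizable, its last $n-j$ rows vanish. The same statement for $A_{j-1}=A_j/u_j$ shows that the $j$th row is $u_j\lambda$, with
\[
\lambda=(0,\dots,0,y_j,*,\dots,*)\in A_j^n.
\]
Then $\lambda\nu=y_ju_j\lambda=\alpha_j\lambda$. So the row vector $b=\lambda g^{-1}$ satisfies $b\nu'=\alpha_jb$. As $\nu'$ is lower triangular and $\nu'_{kk}=0$ for $k>j$, we get $b_k=0$ for $k>j$. Therefore $(b_1,\dots,b_j)\,g_{[j,j]}=(0,\dots,0,y_j)$. Cramer's rule gives $b_jY_j=y_jY_{j-1}$, that is,
\[
b_jf_j=Y_{j-1}\quad\text{in }A_j.
\]
This settles the case $j=1$.

Let $j>1$, and suppose that $f_j$ lies in a prime $\p$ of height one of $A_j$. By induction $Y_{j-1}$ divides $\alpha_{j-1}$, so $\alpha_{j-1}\in\p$. Also $Y_j\in\p$. So over the residue field of $\p$, the span of the first $j$ basis vectors meets the kernel of $g_{[j,n]}$. Both spaces are $\nu$-stable, and $\nu$ is nilpotent on the second. Hence $\nu_{aa}=\alpha_a+\dots+\alpha_j$ lies in $\p$ for some $a\leq j$. The preimage of $\p$ in $A$ has height $n-j$, and it contains the $n-j+1$ independent combinations $\alpha_{j-1}$, $\alpha_a+\dots+\alpha_j$ and $\alpha_{j+1},\dots,\alpha_{n-1}$. This is a contradiction. So $f_j$ is a unit in $A_j$, and hence in $A$.
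\end{proof}

\begin{lemma}\label{lem:link}
Let $g$ be a matrix over a local ring in which $Y_j,Y_{j+1}$ is a regular sequence. If the $j\times j$ minors of one of the blocks $g_{[j,j+1]}$ and $g_{[j+1,j]}$ all lie in $(Y_j,Y_{j+1})$, then the other block has rank $j$ over the residue field.
\end{lemma}

\begin{proof}
By transposition we may assume that the hypothesis concerns $g_{[j,j+1]}$. Put $h=g_{[j+1,j+1]}$, and let $e$ be the last standard column vector. Let $\xi$ and $\xi'$ be the last column and the last row of $\adj h$. Up to sign, their entries are the $j\times j$ minors of $g_{[j,j+1]}$ and of $g_{[j+1,j]}$ respectively. Both have last entry $Y_j$.

Write $\xi=Y_ja+Y_{j+1}b$, where the last entry of $b$ is zero. From $h\xi=Y_{j+1}e$ we get $Y_{j+1}(e-hb)=Y_jha$. So $e-hb=Y_ja'$ for some vector $a'$. Multiply on the left by $\xi'$. Since $\xi'e=Y_j$ and $\xi'hb=Y_{j+1}b_{j+1}=0$, we find $\xi'a'=1$.
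\end{proof}

\section{Application to eigenvarieties: endoscopic points}\label{s:endoscopic}

\subsection{Galois representations and eigenvarieties}\label{ss:galois}
We use the following standard facts, for which see \cite{Ch1}, \cite[Chapter 7]{BC1} and \cite[Section 4]{Ber}. The space $X$ carries a continuous pseudocharacter $T$ of $G_{F,\Sigma}$ and characters $\delta_{v,i}:F_{\tilde v}^\times\to\cO(X)^\times$. Up to a fixed twist, $\delta=(\delta_{v,i})$ is the character of the diagonal torus which records the weight and the Hecke eigenvalues at $p$. At a classical point, $\delta_{v,i}=\unr(\phi_{v,i})\prod_\tau\tau^{-h_{i,\tau}}$. The values of $T$ and $\delta$ topologically generate each completed local ring. A point of algebraic weight has arbitrarily small affinoid neighborhoods in which the non-critical classical points are Zariski dense. At those points the Galois representation is trianguline with parameter $\delta$. We write $A=\widehat\cO_{X,x}$, with maximal ideal $\m$.

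The base change of $\pi$ to $F$ is an isobaric sum of conjugate self-dual discrete representations \cite[Corollaire 5.3]{La}. If $x$ is generic they are cuspidal, since otherwise two Satake parameters at $v$ would have ratio $q_v$. If $\rho$ is irreducible, the base change is itself cuspidal. In both cases it is tempered, and $\rho$ is pure of weight $n-1$ at all finite places \cite{Ca}. For generic $x$ we deduce that
\begin{equation}\label{eq:fg}
H^1_f(F_{\mathfrak l},\ad\rho)=H^1(F_{\mathfrak l},\ad\rho)\ \text{ for $\mathfrak l\nmid p$},\qquad
H^1_f(F_{\tilde v},\ad\rho)=H^1_g(F_{\tilde v},\ad\rho).
\end{equation}

For the rest of this section $x$ is generic and elliptic. Let $\tilde c$ be a complex conjugation. The formula $\theta(\gamma)=\chi(\gamma)^{1-n}\,\tilde c\gamma^{-1}\tilde c$ defines an anti-involution of the group algebra, and $T\circ\theta=T$. Each $\rho_a$ has sign $+1$, by \cite[Theorem 1.2]{BC2} applied to twists of the cuspidal summands of the base change. So we can choose a basis in which $\rho=\bigoplus\rho_a$ is block diagonal and $\rho\circ\theta={}^t\rho$. We let $\tilde c$ act on $\ad\rho$ by $M\mapsto-{}^tM$, and we view $S$ as the group of matrices which are $\pm1$ on each block. By Shapiro's lemma,
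\begin{equation}\label{eq:shapiro}
H^1_f(G_{F^+},\ad\rho)=\bigoplus_aH^1_f(G_{F^+},\ad\rho_a)\oplus\bigoplus_{a<b}H^1_f(G_F,\rho_a\otimes\rho_b^\vee).
\end{equation}
The group $S$ acts trivially on the first sum, and by $\epsilon_a\epsilon_b$ on the term indexed by $a<b$.

\subsection{A finite cover of the eigenvariety}

\begin{proposition}\label{prop:cover}
There is a finite local $A$-algebra $\widetilde A$ with residue field $L$, an action of $S$ on it with $\widetilde A^S=A$, and a deformation $\tilde\rho:G_{F,\Sigma}\to\GL_n(\widetilde A)$ of $\rho$ such that:
\begin{enumerate}
\item[(a)] $\tr\tilde\rho=T$, $\tilde\rho\circ\theta={}^t\tilde\rho$, and $s\in S$ carries $\tilde\rho$ to $s\tilde\rho s^{-1}$;
\item[(b)] $\tilde\rho$ is quasi-trianguline at each $\tilde v$, and $\nu_\tau\in\s(g_\tau)$ for all $\tau$;
\item[(c)] the induced map from the tangent space of $\widetilde A$ to $H^1(G_{F^+},\ad\rho)$ is injective.
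\end{enumerate}
\end{proposition}

\begin{proof}
Let $U$ be a small affinoid neighborhood of $x$. Put $\cO=\cO(U)$ and $E=\cO[G_{F,\Sigma}]/\ker T$. Choose group elements $\gamma_1,\dots,\gamma_N$ which span $E$ over the total ring of fractions of $\cO$. Then $y\mapsto(T(y\gamma_k))_k$ embeds $E$ in $\cO^N$. So $E$ is finite over $\cO$, the map $G_{F,\Sigma}\to E$ is continuous, and the formation of $E$ commutes with shrinking $U$.

\emph{Step 1: matrix units.} After shrinking $U$, we claim that there are elements $e_{ij}\in E$, for $i$ and $j$ in the same block, with
\[
e_{ij}e_{kl}=\begin{cases}e_{il}&j=k,\\0&j\neq k,\end{cases}\qquad \sum_ie_{ii}=1,\qquad\theta(e_{ij})=e_{ji},\qquad\rho(e_{ij})=E_{ij}.
\]
It suffices to find them over the henselian local ring $\cO_{X,x}$. There, $\rho$ identifies the quotient of $E$ by its radical with the algebra of block diagonal matrices \cite[Lemma 1.2.7]{BC1}. Lift a diagonal matrix with distinct entries to a $\theta$-fixed element. The finite commutative algebra that it generates is a product of local rings. This gives the $\theta$-fixed idempotents $e_{ii}$. We have $T(e_{ii})=1$, and therefore $e_{ii}Ee_{ii}=\cO_{X,x}e_{ii}$.

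Fix one index $k$ in each block. For $i\neq k$ in that block, lift $E_{ik}$ to $y\in e_{ii}Ee_{kk}$. Then $\theta(y)y=ue_{kk}$ and $y\theta(y)=ue_{ii}$, where $u=T(\theta(y)y)$ has value $1$ at $x$. Put $e_{ik}=u^{-1/2}y$ and $e_{ij}=e_{ik}\theta(e_{jk})$. This proves the claim.

\emph{Step 2: the cover.} Consider the functor sending a commutative $\cO$-algebra $B$ to the set of $\cO$-algebra maps $f:E\to M_n(B)$ with
\begin{equation}\label{eq:f}
f(e_{ij})=E_{ij},\qquad f\circ\theta={}^tf,\qquad\tr f=T.
\end{equation}
It is represented by a finitely generated $\cO$-algebra $\cO_1$, on which $S$ acts through conjugation of $f$. The algebra $\cO_1$ is generated by the entries $f(y)_{ij}$, where $i$ and $j$ run over the chosen indices, one in each block. Regard $f(y)_{ij}$ as an edge, possibly a loop, joining $i$ and $j$. Its orientation can be reversed, since $f(y)_{ij}=f(\theta y)_{ji}$. The product along a closed path comes from $\cO$:
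\[
f(y_1)_{i_1i_2}f(y_2)_{i_2i_3}\cdots f(y_k)_{i_ki_1}=T(e_{i_1i_1}y_1e_{i_2i_2}y_2\cdots e_{i_ki_k}y_k).
\]
An $S$-invariant monomial has even degree at every vertex, so it is a product of closed paths. Hence $\cO\to\cO_1^S$ is surjective, and $\cO_1$ is finite over $\cO$. If $i$ and $j$ lie in different blocks, then $f(y)_{ij}^2=T(e_{ii}ye_{jj}\theta(y))$ vanishes at $x$. So $\cO_1$ has exactly one point above $x$, namely $f=\rho$.

Next we show that every map from $\cO$ to an algebraically closed field extends to $\cO_1$. Let $V$ be the semi-simple $E$-module over that field with trace $T$. It is the direct sum of the lines $e_{ii}V$. A simple summand $W$ is thus determined by any $i$ with $e_{ii}W\neq0$. The dual of $W$, made into a left module by $\theta$, is a summand of $V$ with the same set of such $i$. So it is isomorphic to $W$. It follows that $V$ has a perfect bilinear form for which $\theta$ is the adjunction. The lines $e_{ii}V$ are mutually orthogonal, so the form is symmetric. Choose a unit vector in one line of each block and transport it by the $e_{ij}$. The resulting orthonormal basis satisfies \eqref{eq:f}.

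Let $\widetilde\cO$ be the quotient of $\cO_1$ by the intersection of the primes lying over minimal primes of $\cO$. Since $\cO$ is reduced, it injects into $\widetilde\cO$ by the last paragraph. So $\widetilde\cO^S=\cO$. We put $\widetilde A=\widetilde\cO\otimes_\cO A$, and we let $\tilde\rho$ be the restriction of $f$ to $G_{F,\Sigma}$. Then $\widetilde A^S=A$, and (a) holds.

\emph{Step 3: properties (b) and (c).} A representation over a field which satisfies \eqref{eq:f} is semi-simple. Indeed, a submodule is a sum of coordinate lines, and its orthogonal complement is a complementary submodule. So at a point of $\widetilde\cO$ above a classical point $z$, the representation $f$ is the Galois representation of $z$. Each component of $\widetilde\cO$ is finite and surjective over a component of $U$. Hence the points above non-critical classical points are Zariski dense. Now (b) follows from Proposition \ref{prop:bhs}(b) and \eqref{eq:diag}, with $w_\tau=1$.

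Let $\xi:\widetilde A\to L[\varepsilon]$ be a tangent vector. By (a), its class in $H^1(G_F,\ad\rho)$ is fixed by $\tilde c$, so it lies in $H^1(G_{F^+},\ad\rho)$. Suppose that the class is zero. Then $\xi\circ T$ is constant. So is $\xi\circ\delta$, by the uniqueness in Proposition \ref{prop:bhs}(a). Thus $\xi(\m)=0$. It follows that, for some matrix $M$, the equality $\xi\circ f=(1+\varepsilon M)\rho(1-\varepsilon M)$ holds on all of $E$. Evaluating at the $e_{ij}$ shows that $M$ commutes with every block diagonal matrix. So $\xi\circ f=\rho$, and $\xi$ is the zero tangent vector.
\end{proof}

\subsection{Upper bounds and local rings}

\begin{lemma}\label{lem:invariants}
Let $S$ act on $L[[z_1,\dots,z_N]]$ so that each variable is either fixed or multiplied by some $\epsilon_a\epsilon_b$ with $a\neq b$. Let $\cC$ be the graph with one edge from $a$ to $b$ for each variable of the second kind. Then the ring of invariants has embedding dimension $N+\cyc(\cC)$.
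\end{lemma}

\begin{proof}
The cotangent space has a basis consisting of the non-constant invariant monomials which are not products of two others. A monomial in the edge variables is invariant exactly when its multiset of edges has even degree at each vertex. A non-empty multiset of this kind contains a repeated edge or a cycle, and each of these is minimal. So the basis consists of the fixed variables, the squares of the edge variables, and the products along cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\widetilde T$ be the tangent space of $\widetilde A$. The matrix $\nu_\tau$ vanishes at the closed point. So for $\xi\in\widetilde T$ we have $\xi(\nu_\tau)\in\varepsilon\,\s(\bar g_\tau)$, by Proposition \ref{prop:cover}(b). This defines a linear map
\begin{equation}\label{eq:tangent}
\widetilde T\longrightarrow\bigoplus_\tau\s(\bar g_\tau).
\end{equation}
A vector in the kernel gives a de Rham deformation. By \eqref{eq:fg} and Proposition \ref{prop:cover}(c), the kernel embeds $S$-equivariantly in $H^1_f(G_{F^+},\ad\rho)$.

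The map \eqref{eq:tangent} is also equivariant, where $S$ acts on the target by conjugation through its action on $D_{\rm dR}(\rho)=\bigoplus_a D_{\rm dR}(\rho_a)$. Both flags respect this decomposition. So we may choose the reduction of the basis vector $e_i$ of Section \ref{ss:pdr} inside the summand to which $\phi_{v,i}$ belongs. If $\phi_{v,i}$ and $\phi_{v,j}$ belong to $\rho_a$ and $\rho_b$, then $S$ acts on $E_{ij}$ by $\epsilon_a\epsilon_b$.

Since $S$ is finite, $\widetilde T$ is isomorphic to a subrepresentation of
\[
W=H^1_f(G_{F^+},\ad\rho)\oplus\bigoplus_\tau\s(\bar g_\tau),
\]
and there is an equivariant surjection $L[[W^\vee]]\to\widetilde A$. Taking invariants gives a surjection $L[[W^\vee]]^S\to A$. By \eqref{eq:shapiro} and Proposition \ref{prop:factor}(a), the graph attached to $W$ is $\cC_x^+$. The theorem follows from Lemma \ref{lem:invariants}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} when the Selmer group vanishes]
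Now $\cC_x^+=\cC_x$ and $\dim W=dn$. The ring $\widetilde A$ is a finite extension of $A$, so it has Krull dimension $dn$. The surjection $L[[W^\vee]]\to\widetilde A$ is therefore an isomorphism, and $A\simeq L[[W^\vee]]^S$. Such a ring is normal and Cohen--Macaulay, and Lemma \ref{lem:invariants} gives its embedding dimension.
\end{proof}

\begin{example}\label{ex:cm}
Assume that $F\not\subset F^+(\zeta_{p^\infty})$ and that $p$ splits completely in $F$. Let $\eta$ be an algebraic character of $G_F$ whose induction to $G_{F^+}$ has distinct Hodge--Tate weights, and put $\psi=\eta/\eta^{\tilde c}$. Suppose that $\pi$ is such that $\rho$ is a twist of $\psi\oplus\psi^2\oplus\dots\oplus\psi^n$. Then $x$ is generic and elliptic for every ordering of the eigenvalues.

In \eqref{eq:shapiro}, the first sum vanishes by finiteness of the class group. The second vanishes by \cite[Theorem 5.4]{NT}, because $\Ind\psi^k$ is a summand of the adjoint of $\Ind\eta^k$, which comes from a Hilbert modular form with complex multiplication by $F$. So Theorem \ref{thm:B} applies at all boolean points attached to $\pi$.

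Every tuple $(\sigma_\tau)$ arises from some ordering. If $n=2$ and $k$ places are critical, then $\dim T_{X,x}=2d+\binom k2$. If $d\geq n-1$, choose at the $a$th place, for $a<n$, the cyclic permutation whose inversions join the vertex $a$ to every $b>a$. Choose the identity at the other places. These permutations are boolean and $\cC_x$ is the complete graph, so
\[
\dim T_{X,x}=dn+\sum_{k=3}^n\binom nk\frac{(k-1)!}{2}.
\]
\end{example}

\section{Application to eigenvarieties: irreducible points}\label{s:irreducible}

From now on $\rho$ is irreducible. Near any point of $X$ with Galois representation $\rho$, the pseudocharacter $T$ is the trace of a continuous representation \cite[Lemma 4.1]{Ber}. Until Section \ref{ss:repeated} we also assume that $x$ is generic.

\subsection{Theta operators and companion forms}\label{ss:theta}
Let $\lambda$ be the weight of $x$. Take a small affinoid neighborhood $U$ of $x$ which is finite over a polydisc $\Omega$ around $\lambda$. It cuts out a summand of the overconvergent forms over $\Omega$. The dual $\mathscr M$ of this summand is finite projective over $\cO(\Omega)$ and faithful over $\cO(U)$. Its completion $M$ at $x$ is a faithful $A$-module, finite free over $\Lambda=\widehat\cO_{\Omega,\lambda}$. The quotient $\overline M=M/\m_\Lambda M$ is dual to the generalized eigenspace of $x$ in weight $\lambda$. Let $M^{\rm cl}$ be the quotient of $\overline M$ dual to the classical forms in that space. Since the crystalline eigenvalues are distinct, the Hecke operators act semi-simply on $M^{\rm cl}$. Thus
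\begin{equation}\label{eq:ss}
M^{\rm cl}\neq0\qquad\text{and}\qquad\m M^{\rm cl}=0.
\end{equation}

For $w=(w_\tau)\in S_n^d$, let $x_w$ be the pair formed by $\rho$ and the characters \eqref{eq:deltaw}. Define $A_w$, $M_w$ and $\overline M_w$ at $x_w$ in the same way. They are zero if $x_w\notin X$. We index the simple roots by pairs $\beta=(\tau,j)$ with $j<n$.

We need the locally analytic BGG resolution \cite[Theorems 26 and 35]{Jo}; see also \cite[Section 3]{Ur} and \cite{OS}. On finite slope forms it gives the following.

\begin{enumerate}
\item[(I)] Let $\mu$ be a weight, or a family of weights, on which $\langle\mu,\beta^\vee\rangle$ is a constant $k\in\Z_{\geq0}$. The $(k+1)$st power of a root vector defines an operator $\Theta_\beta$ from forms of weight $\mu$ to forms of weight $\mu\beta^{-k-1}$. It commutes with the Hecke operators away from $p$, and it multiplies $\delta$ by the algebraic character $\beta^{-k-1}$. If $\mu$ is dominant algebraic, then each $\Theta_\beta$ is surjective, and the classical forms are the common kernel of the $\Theta_\beta$.
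\item[(II)] There is an exact sequence
\[
\bigoplus_{\ell(w)=2}\overline M_w\longrightarrow\bigoplus_\beta\overline M_{s_\beta}\longrightarrow\overline M\longrightarrow M^{\rm cl}\longrightarrow0,
\]
equivariant for the Hecke operators away from $p$. The second map is dual to the $\Theta_\beta$, up to signs. The component $\overline M_w\to\overline M_{s_\beta}$ is zero unless $s_\beta\leq w$.
\end{enumerate}

Let $R$ be the universal ring for deformations of $\rho$, as a representation of $G_{F,\Sigma}$, which are quasi-trianguline at every $\tilde v$. Fix matrices $g_\tau,\nu_\tau,\nu'_\tau$ over $R$. By Proposition \ref{prop:bhs}, $R$ maps to every $A_w$. Since $R$ is topologically generated by traces of Frobenius elements, the maps between the $M_w$ coming from (I) and (II) are $R$-linear.

For $\beta=(\tau,j)$, write $\alpha_\beta$ and $Y_\beta$ for the elements $\alpha_j$ and $Y_j$ attached to $(g_\tau,\nu_\tau)$. Write $\kappa_\tau$ for the last diagonal entry of $\nu_\tau$. By \eqref{eq:diag}, the $\alpha_\beta$ and the $\kappa_\tau$ are coordinates of $\Lambda$.

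The ring $A_w$ is reduced, and each of its components dominates weight space. So \eqref{eq:diag} lets us apply Lemma \ref{lem:rank} at its minimal primes. For $\beta=(\tau,j)$ and $\beta'=(\tau,j+1)$ we obtain:
\begin{equation}\label{eq:kill}
\begin{aligned}
&M_{s_\beta}\text{ is killed by }Y_\beta;\\
&M_{s_{\beta'}s_\beta}\text{ is killed by the $j\times j$ minors of }(g_\tau)_{[j+1,j]};\\
&M_{s_\beta s_{\beta'}}\text{ is killed by the $j\times j$ minors of }(g_\tau)_{[j,j+1]}.
\end{aligned}
\end{equation}

Over the locus $\alpha_\beta=0$, the dual of $\Theta_\beta$ is a map $M_{s_\beta}/\alpha_\beta\to M/\alpha_\beta$ of finite free $\Lambda/\alpha_\beta$-modules. By (I) it is injective modulo $\m_\Lambda$, so it is split injective. Let $N_\beta\subset M$ be the preimage of its image. We have shown that
\begin{equation}\label{eq:N}
M/N_\beta\text{ is free over }\Lambda/\alpha_\beta,\qquad Y_\beta N_\beta\subset\alpha_\beta M,\qquad M^{\rm cl}=M\Big/\Bigl(\sum_\beta N_\beta+\sum_\tau\kappa_\tau M\Bigr).
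\end{equation}

\subsection{Smoothness at boolean points}
Put $m=\dim_LM^{\rm cl}$. The next lemma follows the argument of \cite[Section 4]{Ch2}.

\begin{lemma}\label{lem:mult}
The module $M$ has rank at least $m$ at every minimal prime of $A$.
\end{lemma}

\begin{proof}
The base change of $\pi$ is cuspidal. By \cite[Th\'eor\`emes 5.4 and 5.9]{La}, $\pi$ is the only automorphic representation contributing to $M^{\rm cl}$, and it has multiplicity one. The crystalline eigenvalues being distinct, we get $m=\prod\dim\pi_{\mathfrak l}^{U_{\mathfrak l}}$, where $\mathfrak l$ runs over the places of $\Sigma$ prime to $p$.

Let $(r,N)$ be the Weil--Deligne representation of the family over $U$ at such a place \cite[Section 7.8]{BC1}. We claim that the pair $(r|_{I_{\mathfrak l}},N)$ is constant over $A$. Decompose $A^n=\bigoplus V_i$ so that the residual Frobenius eigenvalues on $V_i$ have weight $n-1+i$. A power of Frobenius commutes with inertia, so inertia preserves each $V_i$. Also $NV_i\subset V_{i-2}$. By purity, $N^i:V_i\to V_{-i}$ is an isomorphism modulo $\m$, hence an isomorphism. So $A^n$ has a Lefschetz decomposition, and the pair is determined by the action of inertia on the primitive parts. That action has finite image, so it is constant.

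Let $Z$ be the component of $U$ below a given minimal prime of $A$, and let $z$ be a sufficiently general classical point of $Z$, attached to $\pi_z$. By the claim, $z$ and $x$ have the same pairs $(r|_{I_{\mathfrak l}},N)$. The Galois representation of $z$ is irreducible, so $\pi_{z,\mathfrak l}$ is tempered, as is $\pi_{\mathfrak l}$. They are therefore full parabolic inductions of discrete series representations which agree up to unramified twists. So they have the same restriction to a maximal compact subgroup, and the classical eigenspace at $z$ has dimension at least $m$. The fiber of $\mathscr M$ at $z$ is dual to the full eigenspace, and its dimension is the generic rank of $\mathscr M$ on $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B} when $\rho$ is irreducible]
By Proposition \ref{prop:factor}(b), $\alpha_\beta=u_\beta Y_\beta$ with $u_\beta\in\m$. Since $\alpha_\beta$ acts injectively on $M$, so does $Y_\beta$. Thus \eqref{eq:N} gives $N_\beta\subset u_\beta M$.

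Let $\mathbf u$ be the sequence of the $dn$ elements $u_\beta$ and $\kappa_\tau$. The ideal it generates contains $\m_\Lambda$, so it is a system of parameters of $A$. The module $M$ is Cohen--Macaulay, so it is free over $\Lambda'=L[[\mathbf u]]$. Its rank is at most $m$, because $M/\mathbf uM$ is a quotient of $M^{\rm cl}$. The ring $A$ acts faithfully on $M$, so it is finite and torsion-free over $\Lambda'$. By Lemma \ref{lem:mult} it has rank one. Since $\Lambda'$ is normal, $A=\Lambda'$.
\end{proof}

\subsection{Singularity at non-boolean points}
We first prove the form of ``partially classical implies partially de Rham'' that we need.

\begin{lemma}\label{lem:pdr}
Let $J$ be a set of simple roots. Let $\p$ be a prime of $A$ which lies in the support of $M/\sum_{\beta\in J}N_\beta$ and satisfies $\p\cap\Lambda=(\alpha_\beta)_{\beta\in J}$. Then each $\nu_\tau$ is diagonalizable over the fraction field of $A/\p$.
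\end{lemma}

\begin{proof}
Let $\Omega_J\subset\Omega$ be the locus where $\langle\mu,\beta^\vee\rangle=\langle\lambda,\beta^\vee\rangle$ for all $\beta\in J$. Let $\mathscr M_J$ be the quotient of $\mathscr M|_{\Omega_J}$ by the images of the duals of the $\Theta_\beta$ with $\beta\in J$. Its completion at $x$ is $M/\sum_{\beta\in J}N_\beta$. The prime $\p\cap\cO(U)$ defines a reduced and irreducible subspace $Z$ of the support of $\mathscr M_J$, which is finite and surjective over $\Omega_J$.

For a uniformizer $\varpi_v$, the valuation of $(\delta_{v,1}\cdots\delta_{v,j})(\varpi_v)$ is bounded on $U$, and it is bounded below on $X$. Twisting by $\beta^{-k-1}$, for $\beta=(\tau,j)$, lowers it by $k+1$ times the valuation of $\varpi_v$. So there is a $k_0$ such that $\Theta_\beta$ kills the forms of weight $\mu$ cut out by $U$ whenever $\langle\mu,\beta^\vee\rangle\geq k_0$. The algebraic weights in $\Omega_J$ with $\langle\mu,\beta^\vee\rangle\geq k_0$ for all $\beta\notin J$ are Zariski dense in $\Omega_J$. A point of $Z$ above such a weight has an eigenform killed by every $\Theta_\beta$, which is classical by (I). Thus the Galois representation is de Rham at a Zariski dense set of points of $Z$.

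Fix $\tau$ above $v$, and write $h_i=h_{i,\tau}$. Form $D^+_{\rm dif}$ for the family over $Z$, at a sufficiently large finite level of the cyclotomic tower. Let $\mathscr D$ be the $\tau$-component of $t^{h_1}D^+_{\rm dif}/t^{h_n+1}D^+_{\rm dif}$. It is a finite projective $\cO(Z)$-module with a linear operator $\nabla$, and it commutes with base change. Consider the set of functions
\[
\Phi=\{\,k-\HT_\tau(\delta_{v,i}) : h_1\leq k\leq h_n,\ 1\leq i\leq n\,\}\subset\cO(Z),
\]
taken without multiplicities. At a de Rham point $\nabla$ is semi-simple, and its eigenvalues are values of these functions. By density, $\prod_{f\in\Phi}(\nabla-f)=0$ on $\mathscr D$.

For an Artin quotient $B$ of $A/\p$, the module $\mathbf D_\tau$ embeds in $\mathscr D\otimes B$, since ${\rm Fil}^{h_1}=\mathbf D_\tau$ and ${\rm Fil}^{h_n+1}=0$. The factors $\nabla-f$ with $f(x)\neq0$ are invertible on $\mathbf D_\tau$. So over $A/\p$ the matrix $\nu_\tau$ is killed by the product of the remaining factors. This polynomial has distinct roots, because $\cO(Z)$ injects into $A/\p$.
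\end{proof}

\begin{theorem}\label{thm:converse}
If $\rho$ is irreducible, $x$ is generic and $X$ is smooth at $x$, then every $\sigma_\tau$ is boolean.
\end{theorem}

\begin{proof}
The ring $A$ is regular, so the maximal Cohen--Macaulay module $M$ is free over $A$. Define $u_\beta$, $y_\beta$ and $f_\beta$ as in Proposition \ref{prop:regular}(a), so that $\alpha_\beta=u_\beta y_\beta$ and $Y_\beta=y_\beta f_\beta$. Let $\mathbf u$ be the sequence formed by the $u_\beta$ and the $\kappa_\tau$.

\emph{Step 1: $\mathbf u$ is a regular system of parameters, and $N_\beta=u_\beta M$.} By \eqref{eq:N} we have $f_\beta N_\beta\subset u_\beta M$. As $f_\beta$ is coprime to $u_\beta$, this gives $N_\beta\subset u_\beta M$.

The module $M/N_\beta$ is free over $\Lambda/\alpha_\beta$, and it is non-zero by \eqref{eq:ss}. So its support contains a prime $\p$ above $(\alpha_\beta)$, necessarily of height one. Write $\beta=(\tau,j)$. By Lemma \ref{lem:pdr}, the $2\times2$ block of $\nu_\tau$ in position $\{j,j+1\}$ is scalar modulo $\p$. Hence $u_\beta\in\p\subset\m$.

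Now $M/\mathbf uM$ is a quotient of $M^{\rm cl}$, so it is killed by $\m$. Since $M$ is free, the $dn$ elements of $\mathbf u$ generate $\m$. Moreover $\sum N_\beta+\sum\kappa_\tau M=\m M$. In the decomposition
\[
\m M/\m^2M=\bigoplus_{u\in\mathbf u}u\cdot(M/\m M),
\]
the module $N_\beta$ maps into the summand indexed by $u_\beta$, so it must map onto it. Nakayama's lemma gives $N_\beta=u_\beta M$.

\emph{Step 2: $\alpha_\beta=u_\beta Y_\beta$.} For every $J$, the prime $(u_\beta)_{\beta\in J}$ satisfies the hypotheses of Lemma \ref{lem:pdr}, by Step 1. So Proposition \ref{prop:regular}(b) applies for each $\tau$, and every $f_\beta$ is a unit. We rescale $u_\beta$ so that $\alpha_\beta=u_\beta Y_\beta$.

\emph{Step 3: condition \eqref{eq:boolean}.} Fix $\beta=(\tau,j)$ and $\beta'=(\tau,j+1)$. Write $u,u',Y,Y'$ for $u_\beta,u_{\beta'},Y_\beta,Y_{\beta'}$. If $Y$ or $Y'$ is a unit, then $\sigma_\tau$ preserves $[j]$ or $[j+1]$, and \eqref{eq:boolean} holds. Assume that neither is a unit.

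Let $A'$ be the quotient of $A$ by all members of $\mathbf u$ other than $u$ and $u'$. It is regular of dimension two, and $uY,u'Y'$ is a system of parameters. So $Y,Y'$ is a regular sequence in $A'$. Put $Q=M\otimes_AA'/(uY,u'Y')$, which is a quotient of $\overline M$. In $A'$ we have
\[
(u,u'Y')\cap(u',uY)=(uu',uY,u'Y'),\qquad\bigl((uY,u'Y'):uu'\bigr)=(Y,Y').
\]
Hence $Q_0=uQ\cap u'Q$ equals $uu'Q$, and it is a non-zero free module over $A'/(Y,Y')$.

For $w$ of length two, let $\psi_w$ be the composite $\overline M_w\to\overline M_{s_\beta}\to\overline M\to Q$ of the maps in (II) and the projection. It vanishes unless $w$ is a product of $s_\beta$ and another simple reflection $s_\gamma$. By Step 1, the image of $\overline M_{s_\gamma}$ in $\overline M$ is $u_\gamma\overline M$. Since (II) is a complex, the image of $\psi_w$ then lies in $uQ\cap u_\gamma Q$. This is zero unless $\gamma=\beta'$, in which case it is $Q_0$.

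Given $e\in\overline M$, choose elements of $\overline M_{s_\beta}$ and $\overline M_{s_{\beta'}}$ with images $uu'e$ and $-uu'e$. By exactness of (II), their sum comes from $\bigoplus_{\ell(w)=2}\overline M_w$. It follows that
\[
Q_0=\operatorname{im}\psi_{s_\beta s_{\beta'}}+\operatorname{im}\psi_{s_{\beta'}s_\beta}.
\]
One of the two images contains an element outside $\m Q_0$. The annihilator of that element in $A'$ is $(Y,Y')$. By \eqref{eq:kill}, the $j\times j$ minors of $(g_\tau)_{[j,j+1]}$ or those of $(g_\tau)_{[j+1,j]}$ lie in $(Y,Y')A'$. By Lemma \ref{lem:link}, the other block has rank $j$ over $L$. Since $\bar g_\tau$ is the permutation matrix of $\sigma_\tau$, this is \eqref{eq:boolean}. Lemma \ref{lem:boolean} completes the proof.
\end{proof}

\subsection{Repeated crystalline eigenvalues}\label{ss:repeated}

\begin{proposition}\label{prop:repeated}
Suppose that $\rho$ is irreducible, with semi-simple linearized crystalline Frobenius at every $\tilde v$. If $\phi_{v,i}=\phi_{v,j}$ for some $v$ and some $i\neq j$, then $X$ is singular at $x$.
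\end{proposition}

\begin{proof}
The representation $\pi_v$ is tempered and unramified, so it is an irreducible principal series. The character of the torus given by $x$ occurs at least twice in its Jacquet module. By Frobenius reciprocity and Schur's lemma, it occurs only once in the largest semi-simple quotient. So the torus does not act by scalars on $M^{\rm cl}$. The weights and the spherical Hecke operators do act by scalars. Hence there is a non-zero tangent vector $\xi:A\to L[\varepsilon]$ along which $T$ and the weight are constant. Since $\rho$ is irreducible, the deformation of $\rho$ along $\xi$ is trivial.

Suppose that $X$ is smooth at $x$, and fix any place $v\mid p$. Let $U$ be a small smooth neighborhood of $x$. By \cite[Corollary 6.3.10]{KPX} there is a proper birational map $U'\to U$ over which $D_{\rm rig}^\dagger[1/t]$ has a filtration whose graded pieces are locally isomorphic to the $\cR(\delta_{v,i})[1/t]$. By smoothness, $\xi$ is tangent to a disc in $U$ which meets the locus where this map is an isomorphism. The disc lifts to $U'$ by properness, and so does $\xi$.

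Thus $D^\dagger_{\rm rig}(\rho|_{G_{F_{\tilde v}}})[1/t]\otimes_LL[\varepsilon]$ has a filtration with graded pieces $\cR_{L[\varepsilon]}(\xi\circ\delta_{v,i})[1/t]$. The whole module is crystalline, so taking $\Gamma$-invariants is exact on this filtration. The linearized Frobenius therefore acts semi-simply on the invariants of each graded piece. It acts there by a constant times $\xi(\delta_{v,i}(\varpi_v))$, so this value lies in $L$. We have shown that $\delta$ is constant along $\xi$. Since $T$ and $\delta$ generate $A$, this contradicts $\xi\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If an eigenvalue is repeated, apply Proposition \ref{prop:repeated}. Otherwise $x$ is generic, by purity. Then Theorem \ref{thm:B} gives one implication and Theorem \ref{thm:converse} gives the other.
\end{proof}

\begin{remark}
We expect that a generic point is smooth if and only if its critical types are boolean and its critical graph is a forest. We have proved this when $\rho$ is irreducible, and among boolean points when the Selmer group vanishes. The arguments of this section do not extend to reducible $\rho$ as they stand. The functions $Y_\beta$ are then defined only on the cover $\widetilde A$, which need not act on $M$.
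\end{remark}

\begin{thebibliography}{BHS2}

\bibitem[Bel]{Bel} J.~Bella\"iche, \emph{Nonsmooth classical points on eigenvarieties}, Duke Math. J. 145 (2008), 71--90.

\bibitem[BC1]{BC1} J.~Bella\"iche and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[BC2]{BC2} J.~Bella\"iche and G.~Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem[Ber]{Ber} J.~Bergdall, \emph{Smoothness of definite unitary eigenvarieties at critical points}, arXiv:1710.02057.

\bibitem[BHS1]{BHS1} C.~Breuil, E.~Hellmann and B.~Schraen, \emph{Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017).

\bibitem[BHS2]{BHS2} C.~Breuil, E.~Hellmann and B.~Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019); arXiv:1702.02192.

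\bibitem[Ca]{Ca} A.~Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

\bibitem[Ch1]{Ch1} G.~Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. reine angew. Math. 570 (2004).

\bibitem[Ch2]{Ch2} G.~Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Di]{Di} Y.~Ding, \emph{Companion points and locally analytic socle for $\GL_2(L)$}, arXiv:1602.08859.

\bibitem[Fo]{Fo} J.-M.~Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).

\bibitem[HHS]{HHS} E.~Hellmann, V.~Hernandez and B.~Schraen, \emph{Patching and multiplicities of $p$-adic eigenforms}, arXiv:2406.01129.

\bibitem[JL]{JL} C.~Johansson and J.~Ludwig, \emph{Endoscopy on $\mathrm{SL}_2$-eigenvarieties}, arXiv:2205.03103.

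\bibitem[Jo]{Jo} O.~T.~R.~Jones, \emph{An analogue of the BGG resolution for locally analytic principal series}, J. Number Theory 131 (2011); arXiv:0912.4756.

\bibitem[KPX]{KPX} K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[La]{La} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press, 2011.

\bibitem[NT]{NT} J.~Newton and J.~A.~Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[OS]{OS} S.~Orlik and M.~Strauch, \emph{On Jordan--H\"older series of some locally analytic representations}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Th]{Th} J.~A.~Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.

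\bibitem[Ur]{Ur} E.~Urban, \emph{Eigenvarieties for reductive groups}, Ann. of Math. 174 (2011).

\bibitem[Wu]{Wu} Z.~Wu, \emph{Local models for the trianguline variety and partially classical families}, arXiv:2103.03823.

\end{thebibliography}

\end{document}
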